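\documentclass[11pt]{article}
\usepackage{amsfonts,amsthm,amssymb,amsmath}
\usepackage{hyperref}

\def\C{\mathbf{C}}
\def\Q{\mathbf{Q}}
\def\R{\mathbf{R}}
\def\Z{\mathbf{Z}}
\def\OO{\mathcal{O}}
\def\LL{\mathcal{L}}
\def\BB{\mathcal{B}}
\def\XX{\mathcal{X}}
\def\ga{\mathfrak{a}}
\def\gd{\mathfrak{d}}
\def\Qbar{\overline{\Q}}
\def\from{\colon}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Trd}{Trd}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\im}{Im}
\newcommand{\abs}[1]{\left\lvert #1 \right\rvert}
\newcommand{\set}[1]{\left\{ #1 \right\}}

\numberwithin{equation}{subsection}
\newtheorem{Theorem}{Theorem}[subsection]
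\newtheorem{lemma}[Theorem]{Lemma}
\newtheorem{Cor}[Theorem]{Corollary}
\newtheorem{prop}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[Theorem]{Definition}
\newtheorem{rmk}[Theorem]{Remark}

\begin{document}
\title{Prime factors of differences of singular moduli of arbitrary discriminant}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the number of primes dividing the norm of a difference of two singular moduli tends to infinity, at an effective rate, with the larger of the two discriminants. No condition is placed on the discriminants. In particular only finitely many such differences are $S$-units, and they are bounded effectively in terms of the cardinality of $S$ alone. When one of the two moduli is $0$, this proves Campagna's uniformity conjecture for singular $S$-units.

The main step is to show that few Galois conjugates of a pair of singular moduli lie near the diagonal. The bound is the same at every place of $\Q$, including the primes which divide the conductors.
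\end{abstract}
\tableofcontents

\section{Introduction: Singular moduli}

A {\em singular modulus} is the $j$-invariant of an elliptic curve with complex multiplication. It is an algebraic integer, and its {\em discriminant} is the discriminant of the endomorphism ring of the curve. Let $j_1\neq j_2$ be singular moduli of discriminants $D_1$ and $D_2$. A prime $p$ divides the norm $N(j_1-j_2)\in\Z$ exactly when the two curves become isomorphic modulo some prime of $\Qbar$ above $p$. When $D_1$ and $D_2$ are fundamental and coprime, Gross and Zagier~\cite{GZ} factored this norm and found that its prime factors are at most $D_1D_2/4$. We are concerned with the opposite question, of how few prime factors it can have. If $S$ is a finite set of primes, we call a nonzero algebraic integer an {\em $S$-unit} if its norm has no prime factor outside $S$.

The first result of this kind is due to Habegger~\cite{Habegger}, who answered a question of Masser by showing that at most finitely many singular moduli are units. Bilu, Habegger and K\"uhne~\cite{BHK} showed that there are none. Li~\cite{Li} then proved that $j_1-j_2$ is never a unit, and neither is $\Phi_m(j_1,j_2)$, where $\Phi_m$ is the $m$th modular polynomial. For nonempty $S$, Herrero, Menares and Rivera-Letelier~\cite{HMR} proved that once $S$ and $j_2$ are fixed, $j_1-j_2$ is an $S$-unit for only finitely many $j_1$. Their proof uses $p$-adic equidistribution and is ineffective. Campagna~\cite{Campagna} obtained effective results for fixed $j_2\neq 0$ and certain sets $S$, and for $j_2=0$ under the generalized Riemann hypothesis. On numerical grounds he also formulated a {\em uniformity conjecture}: for each $s$, only finitely many singular moduli are $S$-units for some set $S$ of $s$ primes.

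The theorem below lets $j_1$, $j_2$ and $S$ all vary, and it is effective. Write $\tau(n)$ for the number of positive divisors of a nonzero integer $n$, and put
\[ \Delta=\max(\abs{D_1},\abs{D_2}),\qquad \LL=\tau(D_1D_2)\log\Delta. \]

\begin{Theorem}\label{mainthm}
There is an effectively computable absolute constant $c>0$ such that, for any two distinct singular moduli, the number of primes dividing $N(j_1-j_2)$ is at least
\[ c\,\frac{\log\Delta}{\log\LL}. \]
In particular it is at least $c'\log\log\Delta$, with $c'>0$ absolute and effective.
\end{Theorem}

\begin{Cor}\label{Sunits}
There is an effectively computable absolute constant $C$ with the following property. Let $j_1,j_2$ be singular moduli, let $m\geq 1$, and let $S$ be a set of $s\geq 1$ primes. If $\Phi_m(j_1,j_2)$ is an $S$-unit, then
\[ \max(m,\abs{D_1},\abs{D_2})\leq \exp\exp(Cs). \]
\end{Cor}

\begin{rmk} We have $\Phi_1(X,Y)=X-Y$, and $0$ is a singular modulus. Thus the uniformity conjecture is the case $m=1$, $j_2=0$ of Cor.~\ref{Sunits}.
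\end{rmk}

\begin{rmk} If $\tau(D_1D_2)$ is bounded by a power of $\log\Delta$, as it is for almost all pairs of discriminants, then Thm.~\ref{mainthm} gives $\gg\log\Delta/\log\log\Delta$ primes. The formula of Gross and Zagier suggests that the true number is a power of $\Delta$. Our method does not reach this, and we have not computed the constants.
\end{rmk}

Thm.~\ref{mainthm} holds because the norm is large and no single prime accounts for much of it. Let $\hgt$ denote the absolute logarithmic Weil height, and put
\[ H=\max(\hgt(j_1),\hgt(j_2)),\qquad \varepsilon=\frac{\log\LL}{\log\Delta}. \]
By the divisor bound, $\varepsilon=O(1/\log\log\Delta)$.

\begin{Theorem}\label{indepth}
There is an effectively computable absolute constant $C$ such that the following holds when $\Delta\geq C$. Let $d$ be the degree of $j_1-j_2$ and let $N$ be its norm. Then $\log\abs{N}\geq (1-C\varepsilon)\,dH$, and for every prime $p$,
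\[ \ord_p(N)\log p\leq C\varepsilon\log\abs{N}. \]
\end{Theorem}

\subsection{Close pairs}

Fix embeddings of $\Qbar$ into $\C$ and into each $\Qbar_p$, with $\ord_p(p)=1$ and $\abs{p}_p=1/p$. For distinct algebraic integers $x,y$ put
\[ m_p(x,y)=-\log\abs{x-y}_p,\qquad m_\infty(x,y)=\log\frac{2\max(1,\abs{x},\abs{y})}{\abs{x-y}}. \]
These numbers are nonnegative. If $v$ is a place of $\Q$ and $Z\geq 1$, we say that $(x,y)$ is {\em $Z$-close at $v$} if $m_v(x,y)>\log Z$. Let $\Omega$ be the orbit of $(j_1,j_2)$ under $\Gal(\Qbar/\Q)$.

\begin{Theorem}\label{dispersion}
There is an effectively computable absolute constant $C$ such that for $\Delta\geq C$, for every place $v$ and every $Z\geq 1$, the proportion of pairs in $\Omega$ which are $Z$-close at $v$ is at most $\LL^{C}HZ^{-1/4000}$.
\end{Theorem}

The essential case is that in which the two curves have complex multiplication by the same field. Then $\Omega$ can be much smaller than the product of the orbits of $j_1$ and $j_2$, so that the distribution of each coordinate says little about the pair. Equidistribution of such orbits is the subject of Khayutin's paper~\cite{Khayutin}, which requires a splitting condition and the absence of exceptional zeros. We need no such hypotheses, because we can afford to lose the factor $\LL^C$. An abnormally small class number is compensated by the factor $H$, a device we take from~\cite{BHK}.

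A close pair yields an isomorphism, of period lattices or of reductions, which almost commutes with complex multiplication. We split it into a linear and an antilinear part, as in Gross and Zagier's computation of local heights~\cite{GZHeegner}, and count pairs according to the linear part. The count is a relative of Linnik's basic lemma. Its local factors are estimated on a Bruhat-Tits tree, following an idea in~\cite{ELMV}.

\subsection{Outline of the paper}

In \S\ref{heights} we deduce the other results of this introduction from Thm.~\ref{dispersion}, by the method of comparing heights introduced in~\cite{Habegger}.

In \S\ref{closepairs} we attach an isomorphism to a close pair and estimate its antilinear part (Prop.~\ref{almostlinear}). At a finite place this uses the crystalline nature of de Rham homology, along with the fact that the maximal order acts on it with bounded denominators, whatever the conductor may be.

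In \S\ref{preparations} we prove some elementary estimates about quadratic polynomials and lattices. In \S\ref{counting} we combine these to prove Thm.~\ref{dispersion}, first for equal CM fields and then for distinct ones.

\section{Heights and the product formula}
\label{heights}

\subsection{Conventions and lower bounds for the height}

All constants, including those implied by $\ll$, are absolute and effectively computable. We write $A\preceq B$ if $A\leq \LL^CB$ for such a constant $C$. Since $\LL\geq 2$, $A\ll B$ implies $A\preceq B$. We order the pair so that $\abs{D_1}=\Delta$, and we put $K_i=\Q(\sqrt{D_i})$.

Let $K$ be an imaginary quadratic field with discriminant $d_K$, character $\chi$ and class number $h_K$. Put $\rho_K=\sqrt{\abs{d_K}}/h_K$. The order $\OO\subset K$ of conductor $f$ has class number
\[ h(\OO)=\frac{h_Kf}{[\OO_K^\times:\OO^\times]}\prod_{\ell\mid f}\left(1-\frac{\chi(\ell)}{\ell}\right) \]
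(\cite{Cox}, Thm. 7.24). Therefore, whenever $\disc\OO$ divides $D_1D_2$,
\begin{equation}\label{classnumber}
\rho_K\preceq \frac{\sqrt{\abs{\disc\OO}}}{h(\OO)}\preceq\rho_K.
\end{equation}

By \cite{BHK}, \S4, a singular modulus $j$ of discriminant $D$ with $\abs{D}\geq 16$ and class number $h(D)$ satisfies
\[ \hgt(j)\geq\frac{\pi\sqrt{\abs{D}}-0.01}{h(D)},\qquad \hgt(j)\geq\frac{3}{\sqrt{5}}\log\abs{D}-9.79. \]
Thus once $\Delta$ exceeds an effective constant, we have
\begin{equation}\label{heightbounds}
H\geq\log\Delta,\qquad H\geq\frac{\sqrt{\Delta}}{h(D_1)},\qquad \rho_{K_1}\preceq H.
\end{equation}

\subsection{Reduction to Thm.~\ref{dispersion}}

\begin{proof}[Proof of Thm.~\ref{indepth}]
Let $\mu_v$ be the mean of $m_v$ over $\Omega$. It is the integral over $y\geq 0$ of the proportion of pairs which are $e^y$-close at $v$. By Thm.~\ref{dispersion}, for every $Y\geq 0$,
\[ \mu_v\leq Y+4000\,\LL^CHe^{-Y/4000}. \]
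Take $Y=4000(C+1)\log\LL$. Since $H\geq\log\Delta$ and $\LL\geq\log\Delta$, we get
\[ \mu_v\ll\log\LL+H/\LL\ll\varepsilon H \]
for every place $v$.

The mean of $\log\abs{x-y}$ over $\Omega$ is $d^{-1}\log\abs{N}$. The mean of $\log\max(1,\abs{x},\abs{y})$ is at least $H$, because the $j_i$ are algebraic integers. Hence $d^{-1}\log\abs{N}\geq H-\mu_\infty$, which gives the first claim. For large $\Delta$ it follows that $dH\leq 2\log\abs{N}$. The second claim now follows from $\ord_p(N)\log p=d\mu_p$.
\end{proof}

\begin{proof}[Proof of Thm.~\ref{mainthm}]
For large $\Delta$ we have $\abs{N}>1$, and summing the last inequality of Thm.~\ref{indepth} over $p\mid N$ shows that there are at least $1/(C\varepsilon)$ such primes. For the remaining $\Delta$ there is at least one, since $j_1-j_2$ is not a unit~\cite{Li}, and it is enough to decrease $c$.
\end{proof}

\begin{proof}[Proof of Cor.~\ref{Sunits}]
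The polynomial $\Phi_m$ is symmetric up to sign, so we may assume $\abs{D_1}\geq\abs{D_2}$. We have $\Phi_m(j_1,j_2)=\prod(j_1-j')$, where $j'$ runs over the invariants of the sublattices with cyclic quotient of order $m$ in a lattice of invariant $j_2$. This lattice is locally isomorphic to its order $\OO$, so one of the sublattices is locally isomorphic to $\Z+m\OO$. The corresponding $j'$ has discriminant $m^2D_2$. The algebraic integer $j_1-j'$ divides an $S$-unit and so is one. Now apply Thm.~\ref{mainthm} to the pair $(j_1,j')$.
\end{proof}

\section{Close pairs and almost linear isomorphisms}
\label{closepairs}

\subsection{Isomorphisms at a place}
\label{spaceM}

Let $K\subset\Qbar$ be an imaginary quadratic field, and let $E_1,E_2$ be nonisomorphic elliptic curves over $\Qbar$ with complex multiplication by orders in $K$. We normalize the actions so that $K$ acts on each $\Lie E_i$ through $K\subset\Qbar$. All isogenies between such curves are then $K$-linear.

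For each place $v$ we define a rational vector space $M$ with a quadratic form $\deg$.
\begin{enumerate}
\item If $v=\infty$, let $M=\Hom_\Q(H_1(E_1(\C),\Q),H_1(E_2(\C),\Q))$, and let $\deg$ be the determinant with respect to oriented bases of integral homology. An {\em isomorphism at $\infty$} is an element of degree $1$ which identifies the integral homology groups.
\item If $v=p$, let $M=\Hom(\overline{E}_1,\overline{E}_2)\otimes\Q$ with its usual degree, where $\overline{E}_i$ is the reduction of $E_i$ over $\overline{\mathbf{F}}_p$. An {\em isomorphism at $p$} is an isomorphism $\overline{E}_1\to\overline{E}_2$.
\end{enumerate}
In either case an element of $M$ induces a map of rational Tate modules $V_\ell E_1\to V_\ell E_2$ for each prime $\ell\neq v$.

There is an orthogonal decomposition $M=M^+\oplus M^-$ into $K$-linear and $K$-antilinear maps, which we write $\iota=\iota^++\iota^-$. We have $M^+=\Hom(E_1,E_2)\otimes\Q$. The space $M^-$ is a line over $K$, except at a prime of ordinary reduction, where it vanishes.

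Suppose that $M^-\neq 0$ and $\deg\iota=1$. Then $\lambda\mapsto\iota^{-1}\lambda$ identifies $M$ with a quaternion algebra $B$, and $\deg$ with its reduced norm. If $v=p$, then $B\otimes\Q_p$ is a division algebra, and so $K_p=K\otimes\Q_p$ is a field.

\begin{prop}\label{almostlinear}
There is an effective absolute constant $Z_0>4^{12}$ with the following property. Suppose that $Z\geq Z_0$ and that $(j(E_1),j(E_2))$ is $Z$-close at $v$. Then there is an isomorphism $\iota$ at $v$ with $\iota^-\neq 0$, such that:
\begin{enumerate}
\item if $v=\infty$, then $0<-\deg\iota^-\leq Z^{-1/2}$;
\item if $v=p$, and $t$ is defined by $p^t=Z^{1/12}$, then
\[ \ord_p(\deg\iota^-)\geq t-2\ord_p(4d_K)-\frac{2}{p-1}. \]
\end{enumerate}
\end{prop}

Since $p^{1/(p-1)}\leq 2$, the condition $Z>4^{12}$ ensures that $t>2/(p-1)$ for every $p$.

\subsection{Case: $v=\infty$}

\begin{lemma}\label{upperhalfplane}
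Suppose $(x,y)$ is $Z$-close at $\infty$, with $Z$ sufficiently large. Then $x=j(z_1)$ and $y=j(z_2)$ for points with $\im z_i\geq 1/2$ and $\abs{z_1-z_2}\ll Z^{-1/3}$.
\end{lemma}

\begin{proof}
For $Z\geq 4$ the hypothesis implies $\abs{x-y}\leq 4\max(1,\abs{x})/Z$. Choose $z_1$ in the standard fundamental domain.

On a half plane $\im z\geq Y$ with $Y$ large, the Fourier expansion of $j$ shows that $\log j$ has a branch whose derivative is within $1$ of $-2\pi i$. If $\im z_1\geq Y+1$, then $y/x=1+O(1/Z)$, and we can solve $j(z_2)=y$ with $\abs{z_1-z_2}\ll 1/Z$.

The rest of the fundamental domain is relatively compact. Near each point $z_0$ of its closure we have $j=j(z_0)+\zeta^r$, where $\zeta$ is a local coordinate and $r\leq 3$. Finitely many such charts suffice. The product of the distances from $\zeta(z_1)$ to the $r$th roots of $y-j(z_0)$ is $\abs{x-y}\ll 1/Z$. So one of these roots is within $O(Z^{-1/3})$ of $\zeta(z_1)$, and it provides $z_2$. All constants depend only on the explicit function $j$.
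\end{proof}

Identify $E_i(\C)$ with $\C/(\Z+\Z z_i)$, with $z_i$ as in the lemma. Let $\iota$ be the $\R$-linear map with $\iota(1)=1$ and $\iota(z_1)=z_2$. Its antilinear part is $w\mapsto \overline{w}\,(z_2-z_1)/(\overline{z}_1-z_1)$, so that
\[ -\deg\iota^-=\frac{\abs{z_1-z_2}^2}{4\im z_1\im z_2}\ll Z^{-2/3}. \]
This is nonzero because $E_1\not\cong E_2$. Part (1) of Prop.~\ref{almostlinear} follows.

\subsection{Case: $v=p$}

Let $W$ be the ring of integers in a finite extension of the completed maximal unramified extension of $\Q_p$. We enlarge $W$ whenever necessary, so that the curves under discussion have good reduction over $W$ and the finitely many isogenies and torsion points we use are defined over it.

\begin{lemma}\label{congruent}
Let $E,E'$ be elliptic curves over $W$ with distinct $j$-invariants, and suppose $\ord_p(j(E)-j(E'))\geq 12t>0$. Then $E$ and $E'$ are isomorphic over $W/\ga$, for some ideal $\ga$ with $\ord_p\ga\geq t$.
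\end{lemma}

\begin{proof}
Let $\varpi$ be a uniformizer of $W$. By \cite{GZ}, Prop. 2.3, the $\varpi$-adic valuation of $j(E)-j(E')$ is $\frac12\sum_{n\geq 1}i_n$, where $i_n$ is the number of isomorphisms $E\to E'$ over $W/\varpi^n$. Each $i_n$ is at most $24$.
\end{proof}

In the situation of Prop.~\ref{almostlinear} we obtain an isomorphism $\iota\from E_1\to E_2$ over $W/\ga$, with $\ord_p\ga\geq t>2/(p-1)$. Reduction of homomorphisms from $W/\ga$ to the residue field is injective, so we may regard $\iota$ as an element of $M$.

\begin{lemma} We have $\iota^-\neq 0$. In particular the reductions are supersingular.
\end{lemma}

\begin{proof}
Otherwise there is a least $m\geq 1$ for which $m\iota$ lifts to some $\lambda\in\Hom(E_1,E_2)$. As $E_1\not\cong E_2$, there is a prime $\ell\mid m$. By minimality $\lambda$ is not divisible by $\ell$, so $\lambda(P)\neq 0$ for some $P\in E_1[\ell]$. But $\lambda(P)\equiv\iota(mP)=0$ modulo $\ga$. A point of prime order in the formal group has order $p$, and its parameter has valuation at most $1/(p-1)$ (\cite{Silverman}, IV.3.2 and IV.6.1). This contradicts $\ord_p\ga>2/(p-1)$.
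\end{proof}

For an elliptic curve $E/W$, let $\mathbf{D}(E)$ be its de Rham homology, that is, the Lie algebra of its universal vector extension. It is free of rank 2 over $W$, and there is a functorial exact sequence
\[ 0\to\Fil E\to\mathbf{D}(E)\to\Lie E\to 0. \]
Let $\vartheta=\sqrt{d_K}$, considered as a quasi-endomorphism, and let $\vartheta_0\in W$ be the same number considered as a scalar. Choose $\beta\in W$ with
\[ \ord_p\beta=\ord_p(2\vartheta_0)+\frac{1}{p-1}. \]
The next lemma removes all dependence on the power of $p$ in the conductors. The estimate for $\Lie\pi$ in its proof is a crude form of a computation of Nakkajima and Taguchi~\cite{NT}.

\begin{lemma}\label{denominators}
Let $E/W$ have supersingular reduction and complex multiplication by any order in $K$. Then $\beta\vartheta$ preserves $\mathbf{D}(E)$.
\end{lemma}

\begin{proof}
Among the isogenies $\pi\from E_0\to E$ with $\End E_0=\OO_K$, choose one of least degree. Its kernel contains no nonzero $\OO_K$-submodule, and in particular it is cyclic.

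Let $z$ be a parameter on the formal group of $E_0$, which contains all the $p$-power torsion. By Weierstrass preparation, $\ord_p(\Lie\pi)$ is the sum of $\ord_pz(Q)$ over the nonzero points $Q$ of $p$-power order in $\ker\pi$. The same formula applies to multiplication by $p^i$ and by $p^{i-1}$. It shows that the sum of $\ord_pz(Q)$ over all $Q\in E_0$ of exact order $p^i$ equals $1$.

Let $Q\in\ker\pi$ have order $p^i$, with $i\geq 1$. The line spanned by $p^{i-1}Q$ is not an $\OO_K$-submodule, so $Q$ generates $E_0[p^i]$ freely over $\OO_K/p^i$. Since $p$ does not split in $K$, this ring has at least $p^{2i}(1-1/p)$ units. They act through automorphisms of the formal group, which preserve $\ord_pz$. Hence $\ord_pz(Q)\leq p^{-2i}(1-1/p)^{-1}$. There are at most $p^i(1-1/p)$ such points in $\ker\pi$, and therefore
\[ \ord_p(\Lie\pi)\leq\sum_{i\geq 1}p^{-i}=\frac{1}{p-1}. \]

Let $\xi_0\in\mathbf{D}(E_0)$ lift a generator of $\Lie E_0$, and put $\xi=\pi((\vartheta+\vartheta_0)\xi_0)\in\mathbf{D}(E)$. Then $\vartheta\xi=\vartheta_0\xi$. The image of $\xi$ in $\Lie E$ has valuation $\ord_p(2\vartheta_0)+\ord_p(\Lie\pi)\leq\ord_p\beta$. On $\Fil E$ the operator $\vartheta$ acts by a square root of $d_K$. Thus $\Fil E+W\xi$ is a $\vartheta$-stable sublattice of $\mathbf{D}(E)$ which contains $\beta\mathbf{D}(E)$.
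\end{proof}

Since $\ord_p\ga>1/(p-1)$, the ideal $\ga$ has topologically nilpotent divided powers. By \cite{Messing}, Ch.~IV--V, $\mathbf{D}$ therefore extends to an additive functor on homomorphisms defined over $W/\ga$. This extension agrees with the usual map for a homomorphism which lifts to $W$, and modulo $\ga$ it is always the usual map.

So $\iota$ induces an isomorphism $\mathbf{D}(E_1)\to\mathbf{D}(E_2)$ which respects $\Fil$ modulo $\ga$. Consider
\[ \eta=\vartheta\iota-\iota\vartheta=2\vartheta\iota^-. \]
By Lemma~\ref{denominators}, $\beta\vartheta$ preserves each $\mathbf{D}(E_i)$. It also preserves $\Fil E_i$, and it acts on both $\Lie E_i$ by the same scalar $\beta\vartheta_0$. It follows that $\beta\eta$ carries $\mathbf{D}(E_1)$ into $\Fil E_2+\ga\mathbf{D}(E_2)$. Hence $\det(\beta\eta)\in\ga$.

The quasi-homomorphisms over $W/\ga$ form a $K$-subspace of $M$ containing $M^+$ and $\iota$, so they make up all of $M$. Thus $B$ acts on the two-dimensional space $\mathbf{D}(E_1)[1/p]$, and the determinant of such an action is the reduced norm. Applying this to $\iota^{-1}\eta$, we find
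\[ t\leq 2\ord_p\beta+\ord_p(\deg\eta)=2\ord_p(4d_K)+\frac{2}{p-1}+\ord_p(\deg\iota^-). \]
This completes the proof of Prop.~\ref{almostlinear}.

\subsection{A bound for distinct CM fields}

\begin{lemma}\label{liouville}
If $K_1\neq K_2$ and $\Delta$ is sufficiently large, then $m_v(j_1,j_2)\leq 30\log\Delta$ for all $v$.
\end{lemma}

\begin{proof}
Suppose the pair is $Z$-close at $v$, with $Z=\Delta^{30}$.

If $v=\infty$, take $z_1,z_2$ as in Lemma~\ref{upperhalfplane}. Then $\im z_i=\sqrt{\abs{D_i}}/2a_i$ for integers $1\leq a_i\leq\sqrt{\Delta}$. The rational number $(\im z_1)^2-(\im z_2)^2$ is nonzero, because $K_1\neq K_2$, and its denominator is at most $4\Delta^2$. Hence $\abs{z_1-z_2}\gg\Delta^{-5/2}$. This gives $Z\ll\Delta^{15/2}$, which is false for large $\Delta$.

If $v=p$, Lemma~\ref{congruent} gives an elliptic curve over $W/\ga$, where $p^{\ord_p\ga}\geq Z^{1/12}$, with endomorphisms $\phi_i$ satisfying $\phi_i^2=D_i$. They do not commute, since the endomorphism algebra is a division algebra with no subfield of degree 4. Their commutator $\psi$ kills the Lie algebra, and therefore so does $\deg\psi=\hat{\psi}\psi$. Thus $\deg\psi$ is a nonzero integer in $\ga$. We get $\Delta^{5/2}\leq\deg\psi\leq 4\Delta^2$, which is again false for large $\Delta$.
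\end{proof}

\section{Elementary preparations}
\label{preparations}

\subsection{Values of quadratic polynomials}

\begin{lemma}\label{roots}
Let $F=AX^2+A'X+A''\in\Z_\ell[X]$, and let $m\geq 1$.
\begin{enumerate}
\item If $F$ is primitive, the solutions of $F(x)\equiv 0\pmod{\ell^m}$ lie in at most two classes modulo $\ell^{\lceil m/2\rceil}$.
\item If $\delta=A'^2-4AA''$ is nonzero, there are at most $2\ell^{\ord_\ell(\delta)/2}$ solutions modulo $\ell^m$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), write $F$ as a product of two primitive polynomials of degree at most 1 over the integers of a splitting field. At a solution one of the factors has valuation at least $m/2$. The leading coefficient of that factor is then a unit, so this confines $x$ to one class modulo $\ell^{\lceil m/2\rceil}$.

For (2), the ultrametric inequality gives $\abs{F(x)}_\ell\geq\abs{\delta}_\ell^{1/2}\abs{x-\alpha}_\ell$, where $\alpha$ is a root of $F$ nearest to $x$. So the solutions form a subset of $\Z_\ell$ of measure at most $2\ell^{-m}\abs{\delta}_\ell^{-1/2}$.
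\end{proof}

The following is a uniform version of a theorem of van der Corput. We use Landreau's argument~\cite{Landreau}.

\begin{lemma}\label{divisorsum}
Let $F$ be a nonzero integer polynomial of degree at most 2 and content $\kappa$. Let $X\geq 3$, and suppose $\abs{F(x)}\leq X^4$ for all integers $\abs{x}\leq X$. Then
\[ \sum_{\abs{x}\leq X,\;F(x)\neq 0}\tau(F(x))^{12}\ll\tau(\kappa)^{12}X(\log X)^{O(1)}. \]
\end{lemma}

\begin{proof}
Since $\tau$ is submultiplicative we may assume $\kappa=1$. Write an integer $n>1$ as a product of as few factors as possible, each of which is prime or at most $n^{1/4}$. At most one factor is $\leq n^{1/8}$, so there are at most 8 factors. Hence
\[ \tau(n)^{12}\ll\sum_{r\mid n,\;r\leq n^{1/4}}\tau(r)^{96}. \]
We apply this with $n=\abs{F(x)}$, so that only $r\leq X$ occur. By Lemma~\ref{roots}(1) and the Chinese remainder theorem, the sum to be estimated is
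\[ \ll X\prod_{\ell\leq X}\Bigl(1+\sum_{m\geq 1}2(m+1)^{96}\ell^{-\lceil m/2\rceil}\Bigr)=X\prod_{\ell\leq X}\bigl(1+O(1/\ell)\bigr). \qedhere \]
\end{proof}

\subsection{Lattices stable under two matrices}

\begin{lemma}\label{tree}
Let $u_1,u_2\in M_2(\Q_\ell)$ and $u\in\Z u_1+\Z u_2$. Suppose that
\[ n=\det(u_1u_2-u_2u_1)\quad\text{and}\quad\delta=(\tr u)^2-4\det u \]
are nonzero elements of $\Z_\ell$. Then the number of homothety classes of lattices in $\Q_\ell^2$ stable under $u_1$ and $u_2$ is at most $1+4\ord_\ell(n)\,\ell^{\ord_\ell(\delta)/2}$.
\end{lemma}

\begin{proof}
We may assume that $\Z_\ell^2$ is stable. Every other class is represented by $\Z_\ell y+\ell^m\Z_\ell^2$ for some $m\geq 1$ and some $y\in\mathbf{P}^1(\Z/\ell^m)$. This lattice is stable exactly when $y$ is an eigenvector of both $u_i$ modulo $\ell^m$. In that case the commutator kills $y$ modulo $\ell^m$, so that $m\leq\ord_\ell n$. Moreover $y$ is a zero modulo $\ell^m$ of the binary form $\det(y,uy)$, which has discriminant $\delta$. Now apply Lemma~\ref{roots}(2) on each of the two affine charts of $\mathbf{P}^1$.
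\end{proof}

\subsection{A sum attached to a binary quadratic form}
\label{binaryform}

Let $Q=aX^2+bXY+cY^2$ be a positive definite integral form with $\abs{b}\leq a\leq c$. Put $\gd=4ac-b^2$, so that $3ac\leq\gd\leq 4ac$. For $x=(x_1,x_2)\in\Z^2$ define
\begin{align*}
\delta_x&=4Q-(x_1X+x_2Y)^2\\
&=(4a-x_1^2)X^2+(4b-2x_1x_2)XY+(4c-x_2^2)Y^2,\\
n(x)&=\gd-(cx_1^2-bx_1x_2+ax_2^2).
\end{align*}
The discriminant of $\delta_x$ is $-16n(x)$. Let $e(x)$ be the greatest common divisor of the coefficients of $\delta_x$, and let
\[ \BB=\set{x\in\Z^2\;:\;\abs{x_1}\leq 3\sqrt{a},\;\abs{x_2}\leq 3\sqrt{c},\;n(x)\neq 0}. \]

\begin{prop}\label{holder}
For every subset $\XX\subset\BB$,
\[ \sum_{x\in\XX}\tau(n(x))^3\sqrt{e(x)}\ll(\tau(\gd)\log\gd)^{O(1)}\,\sqrt{\gd}\,\left(\frac{\#\XX}{\sqrt{\gd}}\right)^{1/4}. \]
\end{prop}

\begin{proof}
By H\"older's inequality the sum is at most
\[ \Bigl(\sum_{\BB}e(x)\Bigr)^{1/2}\Bigl(\sum_{\BB}\tau(n(x))^{12}\Bigr)^{1/4}(\#\XX)^{1/4}. \]
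It is enough to bound each of the two sums over $\BB$ by $(\tau(\gd)\log\gd)^{O(1)}\sqrt{ac}$.

Suppose $g\mid e(x)$. Then $64ac\equiv 4x_1^2x_2^2\equiv 16b^2\pmod{g}$, so $g\mid 16\gd$. We claim that the number of $x\in\BB$ with $g\mid e(x)$ is $\ll\tau(g)^2\sqrt{ac}/g$. This will bound the first sum.

First consider those $x$ with $x_1^2\neq 4a$. If there are any, then $g\leq\abs{4a-x_1^2}\leq 5a\leq 5c$. By Lemma~\ref{roots}(1), each $x_i$ lies in at most $\tau(g)$ classes modulo an integer which is at least $\sqrt{g}$. So there are $\ll\tau(g)\sqrt{a/g}$ choices of $x_1$ and $\ll\tau(g)\sqrt{c/g}$ choices of $x_2$.

If instead $x_1^2=4a$, then $n(x)\neq 0$ forces $4b-2x_1x_2\neq 0$. This is a multiple of $g$ of absolute value at most $22\sqrt{ac}$, and together with $x_1$ it determines $x_2$. The claim follows.

For the second sum, fix $x_1$ and regard $n(x)$ as a polynomial in $x_2$. Its content $\kappa$ divides $a$, $bx_1$ and $\gd-cx_1^2$. Thus $\kappa$ divides $\gd x_1^2=4acx_1^2-(bx_1)^2$, and so it divides $\gd^2$. On the relevant range we have $\abs{n(x)}\leq 27ac\leq(3\sqrt{c})^4$. Apply Lemma~\ref{divisorsum} with $X=3\sqrt{c}$, and sum over $x_1$.
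\end{proof}

\section{Counting close pairs}
\label{counting}

\subsection{Case: $K_1=K_2$}

\begin{prop}\label{samefield}
Let $j_1\neq j_2$ have complex multiplication by orders $\OO_1,\OO_2$ in the same field $K$. For every place $v$ and every $Z\geq Z_0$, the proportion of pairs in the $\Gal(\Qbar/K)$-orbit of $(j_1,j_2)$ which are $Z$-close at $v$ is $\preceq\rho_KZ^{-1/2000}$.
\end{prop}

The proof occupies the rest of this subsection. Choose curves $E_i$ with invariants $j_i$, and let $M$ be as in \S\ref{spaceM}. Put $\OO=\OO_1\cap\OO_2$; its discriminant divides $D_1D_2$. If $v=p$, let $\OO'$ be the order which is maximal at $p$ and agrees with $\OO$ elsewhere. If $v=\infty$, let $\OO'=\OO$.

For a finite id\`ele $s$ of $K$, let $sE_i$ be the curve with a quasi-isogeny to $E_i$ which identifies $T_\ell(sE_i)$ with $s_\ell T_\ell E_i$ for all $\ell$. The pair $(j(sE_1),j(sE_2))$ depends only on the class of $s$ in $\Pic\OO=\hat{K}^\times/K^\times\hat{\OO}^\times$. By the main theorem of complex multiplication (\cite{Shimura}, Thms. 5.4 and 5.7), it is the image of $(j_1,j_2)$ under the Artin symbol of $s^{-1}$.

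Call $s$ {\em close} if this pair is $Z$-close at $v$. We must bound the proportion of close classes in $\Pic\OO$. Let $\Sigma$ be their image in $\Pic\OO'$. The proportion is at most $\#\Sigma/h(\OO')$, and we may assume that $\Sigma$ is nonempty.

Let $s$ be close, and apply Prop.~\ref{almostlinear} to $sE_1$ and $sE_2$. The two quasi-isogenies $sE_i\to E_i$ are $K$-linear and have the same degree. So we may transport the resulting isomorphism to an element $\iota\in M$. It satisfies the estimates of Prop.~\ref{almostlinear}, as well as
\begin{equation}\label{matching}
\deg\iota=1,\qquad\iota^-\neq 0,\qquad\iota(s_\ell T_\ell E_1)=s_\ell T_\ell E_2\quad\text{for all }\ell\neq v.
\end{equation}

\begin{defn} Let $\Lambda=\Hom(E_1,E_2)$ if $v=\infty$. If $v=p$, let $\Lambda$ be the set of elements of $\Hom(E_1,E_2)[1/p]$ of integral degree. This is a lattice in $M^+$, because $K_p$ is a field. Choose a basis $\lambda_1,\lambda_2$ of $\Lambda$ in which $\deg$ is a reduced form $Q$. We use the notation of \S\ref{binaryform} for this form.
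\end{defn}

\begin{lemma}\label{disc}
The number $\gd$ equals $\abs{\disc\OO'}$, or possibly $4\abs{\disc\OO'}$ if $v=2$.
\end{lemma}

\begin{proof}
We compare the two sides one prime at a time. Let $\ell\neq v$. One of the two local orders contains the other. Duality of isogenies preserves degrees, so we may assume $\OO_{1,\ell}\subset\OO_{2,\ell}$. Each $T_\ell E_i$ is free of rank one over $\OO_{i,\ell}$. Hence $\Lambda\otimes\Z_\ell=\OO_{2,\ell}\lambda_0$, where $\deg\lambda_0$ is $[\OO_{2,\ell}:\OO_{1,\ell}]$ up to a unit. The discriminant of this lattice is that of $\OO_{1,\ell}=\OO'_\ell$, up to a unit.

At $v=p$ we have $\Lambda\otimes\Z_p=\OO_{K,p}\lambda_0$, with discriminant $d_K(\deg\lambda_0)^2$. Here $\ord_p(\deg\lambda_0)$ is the least nonnegative valuation of a degree on $M^+\otimes\Q_p$. It is $0$ if $p$ is ramified, and at most $1$ if $p$ is inert. If $p$ is inert and odd, Prop.~\ref{almostlinear} gives $\ord_p(\deg\iota^-)\geq t-2/(p-1)>0$. Then $\deg\iota^+=1-\deg\iota^-$ is a unit at $p$, and the valuation is again $0$.
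\end{proof}

Given a close $s$ and its element $\iota$, put
\[ u_i=\iota^{-1}\lambda_i\in B,\qquad x_i=\Trd u_i=\deg(\iota+\lambda_i)-\deg\iota-\deg\lambda_i. \]
The vector $x=(x_1,x_2)$ depends only on $\iota^+$, and it determines $\iota^+$.

For $\ell\neq v$ the $\lambda_i$ carry $s_\ell T_\ell E_1$ into $s_\ell T_\ell E_2$, since they are $K$-linear. So the $u_i$ preserve $s_\ell T_\ell E_1$. If $v=p$, they also lie in the maximal order of $B\otimes\Q_p$, because their norms are integers. Therefore $x\in\Z^2$.

The form $\delta_x$ is $4\Nrd u-(\Trd u)^2$, evaluated at $u=Xu_1+Yu_2$. That is, it is four times the norm of the traceless part of $u$. The reduced norm of a commutator is four times the Gram determinant of the traceless parts, and so
\begin{equation}\label{nformula}
\Nrd(u_1u_2-u_2u_1)=n(x)=\gd\,(1-\deg\iota^+)=\gd\deg\iota^-\neq 0.
\end{equation}
The second equality comes from inverting the Gram matrix of $Q$. Since $\deg\iota^+\leq 2$, the Cauchy-Schwarz inequality in $M^+$ shows that $x\in\BB$.

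Let $\XX\subset\BB$ be the set of vectors which arise in this way from close id\`eles.

\begin{lemma}\label{fewx}
We have $\#\XX\ll\sqrt{\gd}\,Z^{-1/480}$.
\end{lemma}

\begin{proof}
We will find a number $R$ with $Z^{1/120}\leq R\leq\gd$ for which
\begin{equation}\label{Xbound}
\#\XX\ll\sqrt{ac}\,R^{-1/2}+\sqrt{a}.
\end{equation}
This is enough, because $R\leq 4c^2$ gives $\sqrt{a}\ll\sqrt{ac}\,R^{-1/4}$. Recall that for fixed $x_1$, $n(x)$ is a quadratic polynomial in $x_2$ with leading coefficient $-a$.

If $v=\infty$, take $R=Z^{1/2}$. By Prop.~\ref{almostlinear} and Eq.~\eqref{nformula}, each $x\in\XX$ satisfies $1\leq\abs{n(x)}\leq\gd/R$. So $x_2$ is within $2\sqrt{c/R}$ of one of the two roots of the polynomial. Summing over $x_1$ gives Eq.~\eqref{Xbound}.

Suppose $v=p$. The maximal order of $B\otimes\Q_p$ has commutative residue field, so $p\mid n(x)$ by Eq.~\eqref{nformula}. By Prop.~\ref{almostlinear} and Lemma~\ref{disc} we also have
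\[ \ord_pn(x)\geq t-\ord_p(16d_K)-\frac{2}{p-1}\geq t-9. \]
Together these show that $n(x)$ is divisible by $R=p^k$, where $k=\lceil t/10\rceil$. We have $Z^{1/120}\leq R\leq n(x)\leq\gd$.

Let $\nu=\ord_pa$. Then $\nu\leq 1$, since $\lambda_1/p\notin\Lambda$. If $\nu=1$, then $u_1$ lies in the maximal ideal at $p$, so that $p\mid x_1$; and also $a\geq p$. In either case there are $\ll\sqrt{a}\,p^{-\nu/2}$ choices for $x_1$. For each of them the content of the polynomial has valuation at most $\nu$. By Lemma~\ref{roots}(1) there are then $\ll\sqrt{c}\,p^{-(k-\nu)/2}+1$ choices for $x_2$. This proves Eq.~\eqref{Xbound}.
\end{proof}

\begin{lemma}\label{fibers}
Each $x\in\XX$ arises from at most $2\tau(n(x))^3\sqrt{e(x)}$ classes in $\Sigma$.
\end{lemma}

\begin{proof}
If $(s,\iota)$ satisfies Eq.~\eqref{matching} and $\alpha\in K^\times$, then so does $(\alpha s,\alpha\iota\alpha^{-1})$. This change preserves $\iota^+$ and the class of $s$, and it multiplies $\iota^-$ by $\alpha/\overline{\alpha}$. Now $x$ determines $\iota^+$ and $\deg\iota^-$, and so it determines $\iota^-$ up to an element of $K$ of norm 1. By Hilbert's Theorem 90, we may use a single $\iota$ for all the classes which give rise to $x$.

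Since $\hat{\Q}^\times=\Q^\times\hat{\Z}^\times$, the class of $s$ in $\Pic\OO'$ is determined by the classes of the $s_\ell$ in $K_\ell^\times/\Q_\ell^\times\OO'^\times_\ell$. If $\ell=v$, this group has order at most 2.

Let $\ell\neq v$. We claim that the class of $s_\ell$ is determined by the homothety class of the lattice $s_\ell T_\ell E_1$. Suppose $s'_\ell$ also satisfies Eq.~\eqref{matching}, and that $s'_\ell T_\ell E_1=rs_\ell T_\ell E_1$ with $r\in\Q_\ell^\times$. Applying $\iota$ gives the same relation for $E_2$. Hence $s'_\ell/rs_\ell$ lies in $\OO_{1,\ell}^\times\cap\OO_{2,\ell}^\times=\OO'^\times_\ell$, as claimed.

The lattice $s_\ell T_\ell E_1$ is stable under $u_1$ and $u_2$. For one of $u=u_1,u_2,u_1+u_2$, the number $(\tr u)^2-4\det u$ has valuation $\ord_\ell e(x)$. By Lemma~\ref{tree} and Eq.~\eqref{nformula}, the number of possible classes of $s_\ell$ is at most
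\[ 1+4\ord_\ell(n(x))\,\ell^{\ord_\ell(e(x))/2}\leq(1+\ord_\ell n(x))^3\,\ell^{\ord_\ell(e(x))/2}. \]
Now take the product over $\ell$.
\end{proof}

By Lemma~\ref{disc}, $\gd$ divides $4D_1D_2$, so that $\tau(\gd)\log\gd\preceq 1$. Lemma~\ref{fibers}, Prop.~\ref{holder} and Lemma~\ref{fewx} now give
\[ \#\Sigma\leq 2\sum_{x\in\XX}\tau(n(x))^3\sqrt{e(x)}\preceq\sqrt{\gd}\,Z^{-1/1920}. \]
Finally, $\sqrt{\gd}/h(\OO')\preceq\rho_K$ by Lemma~\ref{disc} and Eq.~\eqref{classnumber}. This proves Prop.~\ref{samefield}.

The set $\Omega$ is a union of $\Gal(\Qbar/K)$-orbits, and $\rho_K\preceq H$ by Eq.~\eqref{heightbounds}. Since Thm.~\ref{dispersion} is trivial for bounded $Z$, it holds when $K_1=K_2$.

\subsection{Case: $K_1\neq K_2$}

Here we move $j_1$ while keeping $j_2$ fixed. Two conjugates of $j_1$ which are close to the same point are close to each other, and so Prop.~\ref{samefield} applies to them.

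Let $F_i=K_i(j_i)$ be the ring class field of discriminant $D_i$. It is Galois over $\Q$. The group $G_i=\Gal(F_i/K_i)$ is abelian and permutes the conjugates of $j_i$ simply transitively. Any automorphism which is nontrivial on $K_i$ acts on $G_i$ by inversion. By genus theory, $\#G_i[2]\leq\tau(D_i)$. For these facts see \cite{Cox}, \S\S3, 9 and 11.

Put $\Gamma=\Gal(F_1F_2/K_1F_2)$. This group fixes every conjugate of $j_2$, and it embeds in $G_1$.

\begin{lemma}\label{Gamma}
We have $1/\#\Gamma\preceq H/\sqrt{\Delta}$.
\end{lemma}

\begin{proof}
Choose $\sigma\in\Gal(F_1F_2/K_2)$ which is nontrivial on $K_1$. For $g\in\Gal(F_1F_2/K_1K_2)$, the commutator $g\sigma g^{-1}\sigma^{-1}$ is trivial on $F_2$ and equals $g^2$ on $F_1$. So $\Gamma$ contains the squares of a subgroup of index at most 2 in $G_1$. Hence $\#\Gamma\geq h(D_1)/2\tau(D_1)$, and we conclude by Eq.~\eqref{heightbounds}.
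\end{proof}

Let $P$ be the proportion of pairs in $\Omega$ which are $Z$-close at $v$. We may assume that $Z\geq 8Z_0$. By Lemma~\ref{liouville}, $P=0$ unless $Z\leq\Delta^{30}$, so we assume this too.

Suppose that $(x,y)$ and $(x',y)$ are $Z$-close at $v$, with $x\neq x'$. Then $(x,x')$ is $(Z/8)$-close at $v$. At a finite place this follows from the ultrametric inequality. At $\infty$, both $\abs{x-y}$ and $\abs{x'-y}$ are less than $4\max(1,\abs{y})/Z$, and $\max(1,\abs{y})\leq 2\max(1,\abs{x})$. Thus $\abs{x-x'}<16\max(1,\abs{x})/Z$, as required.

For $(x,y)\in\Omega$, let $\theta(x,y)$ be the proportion of $\gamma\in\Gamma$ for which $(\gamma x,y)$ is $Z$-close at $v$. The mean of $\theta$ over $\Omega$ is $P$. By the previous paragraph, $\theta(x,y)^2$ is at most the proportion of $(\gamma,\gamma')\in\Gamma^2$ for which either $\gamma=\gamma'$ or $(\gamma x,\gamma'x)$ is $(Z/8)$-close.

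Fix $\gamma\neq\gamma'$ and let $(x,y)$ run over $\Omega$. Then $x$ runs uniformly over $G_1j_1$. Since $G_1$ is abelian, $(\gamma x,\gamma'x)$ runs uniformly over one $\Gal(\Qbar/K_1)$-orbit of pairs of distinct singular moduli, both of discriminant $D_1$. For such a pair the role of $\LL$ is played by $\tau(D_1^2)\log\Delta\leq\LL^2$.

By the Cauchy-Schwarz inequality, Prop.~\ref{samefield}, Lemma~\ref{Gamma} and Eq.~\eqref{heightbounds},
\[ P^2\leq\frac{1}{\#\Omega}\sum_{\Omega}\theta^2\preceq\frac{1}{\#\Gamma}+\rho_{K_1}Z^{-1/2000}\preceq H\left(\Delta^{-1/2}+Z^{-1/2000}\right). \]
As $Z\leq\Delta^{30}$ and $H\geq 1$, we get $P\preceq HZ^{-1/4000}$. This finishes the proof of Thm.~\ref{dispersion}.

\end{document}
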